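# Topologically expanding rational maps are limits of hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a rational map *topologically expanding* if every nondegenerate continuum meeting its Julia set grows to a definite size under iteration. We prove that every such map is a limit of hyperbolic maps. If its Julia set is the sphere, it also lies in the support of the bifurcation measure. This applies to every Collet–Eckmann map, which answers a question of Astorg, Gauthier, Mihalache and Vigny. It also applies to all topological Collet–Eckmann maps and all summable maps. We assume no rate of expansion, no bound on critical recurrence and no transversality.

## 1. Introduction

Fatou's conjecture asserts that hyperbolic maps are dense in the space $\mathrm{Rat}_d$ of rational maps of degree $d\ge2$. The following maps are known to be limits of hyperbolic maps.

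- Misiurewicz maps, by Aspenberg [A1, A2]. The remaining case of flexible Lattès maps is due to Buff and Gauthier [BG]. See also Buff–Epstein [BE] and Gauthier [G].
- Collet–Eckmann maps with $J\neq\hat{\mathbb C}$, by Rivera-Letelier's connecting lemma for backward contracting maps [R] together with [A2]. The slowly recurrent ones are even density points of hyperbolic maps [ABC].
- A positive-measure set of Collet–Eckmann maps with $J=\hat{\mathbb C}$, by Astorg, Gauthier, Mihalache and Vigny [AGMV]. These maps have simple critical points and satisfy several quantitative restrictions on recurrence.
- Certain maps with explicit puzzles. These include finitely renormalizable polynomials without neutral cycles, by Kozlovski and van Strien [KS] following Yoccoz, and maps with Cantor Julia sets [PYZ].

In [AGMV, §1] it is asked whether *every* Collet–Eckmann rational map is a limit of hyperbolic maps. We prove this under a much weaker, purely topological hypothesis.

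**Definition.** A map $f\in\mathrm{Rat}_d$ is *topologically expanding* if there is $e>0$ such that every continuum $E$ that meets $J(f)$ and is not a point satisfies $\operatorname{diam}f^n(E)>e$ for some $n\geq 0$.

This is a form of Kato's continuum-wise expansivity [K]. We write $\mu_{\rm bif}$ for the bifurcation measure on the moduli space $\mathrm{Rat}_d/\mathrm{PSL}_2(\mathbb C)$.

**Theorem A.** *Every topologically expanding map $f\in\mathrm{Rat}_d$ is a limit of hyperbolic maps. If $J(f)=\hat{\mathbb C}$, these maps can be chosen with all critical points periodic, and $[f]\in\operatorname{supp}\mu_{\rm bif}$.*

**Corollary B.** *The conclusions of Theorem A hold in each of the following cases.*

1. *(Collet–Eckmann.) The map $f$ has no parabolic cycle, and $|Df^n(f(c))|$ grows exponentially for each critical point $c\in J(f)$ whose forward orbit contains no other critical point.*
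2. *(Topological Collet–Eckmann.) There is $\lambda>1$ such that $|Df^n(p)|\ge\lambda^n$ for every $n$ and every $p\in J(f)$ of period $n$.*
3. *(Summable.) The map $f$ has no neutral cycle, and $\sum_n|Df^n(f(c))|^{-1}<\infty$ for each critical point $c\in J(f)$.*

*Moreover, $\operatorname{supp}\mu_{\rm bif}$ is exactly the closure of the set of classes of Collet–Eckmann maps with $J=\hat{\mathbb C}$.*

Theorem A comes from a connecting lemma that controls all critical orbits at once. Write $J=J(f)$, let $\mathcal C$ be the set of critical points in $J$, and put $m=\#\mathcal C$.

**Theorem C.** *Let $f$ be topologically expanding and not a flexible Lattès map. For each $c\in\mathcal C$, let $a_c$ be a holomorphic map from a neighbourhood of $f$ in $\mathrm{Rat}_d$ to $\hat{\mathbb C}$, with $a_c(f)\in J$. Then there are maps $g$ arbitrarily close to $f$ such that:*

- *each critical point $c$ of $f$ persists as a critical point $c(g)$ of the same local degree;*
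- *for each $c\in\mathcal C$ there is $n_c\ge1$ with $g^{n_c}(c(g))=a_c(g)$.*

Along the way we show that such an $f$ has no invariant line field on its Julia set (Proposition 4.1).

**Method.** The proofs in [A1] and [AGMV] use transversality and distortion estimates to carry a small set of parameters to a large scale in the dynamical plane. We reach the large scale by compactness instead. If it is not reached, there is a nontrivial continuum of maps whose critical orbits shadow those of $f$ forever (§7).

To exclude such a continuum we build a puzzle for $f$ from topological expansion alone (§3). We show that shadowing preserves this puzzle, and then apply the rigidity theorem for complex box mappings [KS, CDKS] (§6). That theorem is the one deep result we import. The principle that rigidity makes parameter pieces shrink comes from the theory of polynomial puzzles.

## 2. Preliminaries

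Distances are spherical unless stated otherwise, and $D(x,r)$ denotes an open disc. A *pullback of order $n$* of a connected set $W$ is a component of $f^{-n}(W)$.

### 2.1. Shrinking of pullbacks

Given $r_0>0$, let $\eta(n)$ be the supremum of the diameters of all pullbacks of order at least $n$ of the discs $D(x,r_0)$, $x\in J$.

**Lemma 2.1.** *The map $f$ is topologically expanding if and only if $\eta(n)\to0$ for some $r_0>0$.*

*Proof.* Suppose $\eta(n)\to0$. Let $E$ be a continuum meeting $J$ whose iterates all have diameter at most $r_0/2$. Then $E$ lies in pullbacks of every order, so it is a point.

Conversely, let $e$ be as in the definition. By Hausdorff compactness, for each $\varepsilon>0$ there is $N(\varepsilon)$ with this property: a continuum $E$ meeting $J$ with $\operatorname{diam}f^j(E)\le e$ for $0\le j\le N(\varepsilon)$ has diameter less than $\varepsilon$. Choose $r_0$ so that all pullbacks of order at most $N(e)$ of discs of radius $r_0$ have diameter less than $e$.

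Let $W$ be a pullback of order $n$ of $D(x,r_0)$, with $x\in J$. Let $\gamma$ be a path in $W$ starting at a fixed preimage of $x$. If $\max_{j\le n}\operatorname{diam}f^j(\gamma)\ge e$, shorten $\gamma$ until the maximum equals $e$, and let $j$ attain it. Then $n-j>N(e)$, and $f^j(\gamma)$ contradicts the choice of $N(e)$. So the maximum is less than $e$. Hence $\operatorname{diam}W\le2\varepsilon$ when $n\ge N(\varepsilon)$. ∎

From now on $f$ is topologically expanding and $r_0$ is as in Lemma 2.1. We use three consequences.

**(E1)** For every $\varepsilon>0$ there is $\delta>0$ such that all pullbacks of the discs $D(x,\delta)$, $x\in J$, have diameter less than $\varepsilon$. Indeed, Lemma 2.1 leaves only finitely many orders to consider.

**(E2)** For small $\delta$, all pullbacks of a simply connected domain contained in such a disc are simply connected. This follows by induction, since by (E1) each pullback contains at most one critical value of $f$.

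**(E3)** The Fatou set is the union of the attracting basins. Indeed, if $\operatorname{dist}(f^n(z),J)<r_0$ for infinitely many $n$, then $\operatorname{dist}(z,J)\le\eta(n)$ for these $n$, so $z\in J$. This excludes parabolic basins and rotation domains, and Sullivan's theorem does the rest.

If $m=0$, then $f$ is hyperbolic. We therefore assume $m\ge1$.

### 2.2. Standard tools

The theorems of plane topology quoted here and in §3 are classical; see [W].

**Lemma 2.2.** *Let $D_i$ be Jordan discs with pairwise disjoint closures, with diameters tending to zero if there are infinitely many. If $E$ is finite, then $\hat{\mathbb C}\setminus(E\cup\bigcup D_i)$ is connected.*

*Proof.* By Moore's theorem, collapsing each $\overline{D_i}$ to a point gives a sphere. So $Y=\hat{\mathbb C}\setminus(E\cup\bigcup\overline{D_i})$ is homeomorphic to the complement of a countable set in a sphere, and is connected.

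By Sierpiński's theorem, a continuum is not a countable union of two or more disjoint nonempty closed sets. Hence every closed disc centred outside $\bigcup D_i$ meets $Y$. Thus $Y$ is dense in the set in question. ∎

**(T1) Holomorphic motions.** Let $(h_s)$ be a holomorphic motion of a subset of $\hat{\mathbb C}$ over a connected reduced complex space. Then each $h_s$ extends to a quasiconformal homeomorphism of $\hat{\mathbb C}$. To see this, join $s$ to the base point by a finite chain of holomorphic discs, and apply Słodkowski's theorem [S] on each disc.

**(T2) Rickman's lemma** [DH, Lemma 2]. Suppose a homeomorphism of $\hat{\mathbb C}$ agrees on a compact set with a quasiconformal homeomorphism of $\hat{\mathbb C}$, and is uniformly quasiconformal off that set. Then it is quasiconformal.

**(T3) Bounded degree.** Let $\psi:\hat P\to\hat W$ be a proper holomorphic map of degree at most $D$ between bounded simply connected plane domains. Let $W\Subset\hat W$ be a Jordan disc and $P$ a component of $\psi^{-1}(W)$. Then
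$$\operatorname{mod}(\hat P\setminus\overline P)\ge D^{-1}\operatorname{mod}(\hat W\setminus\overline W).$$
Moreover, for any disc $\Delta\subset W$, the set $P\cap\psi^{-1}(\Delta)$ contains a round disc of radius at least $\kappa\operatorname{diam}P$. Here $\kappa>0$ depends only on $D,\hat W,W,\Delta$. This follows from the modulus bound, the Schwarz lemma and Koebe's theorem.

### 2.3. Box mappings

In this paper a *box mapping* is a holomorphic map $F:U\to V$ with finitely many critical points such that:

- $V$ is a finite union of Jordan discs with disjoint closures;
- the components of $U$ are Jordan discs with disjoint closures, each compactly contained in $V$ and mapped properly onto a component of $V$.

A *puzzle piece of depth $n$* is a component of $F^{-n}(V)$. Put $K(F)=\bigcap_nF^{-n}(V)$, and let $P_n(x)$ be the puzzle piece of depth $n$ containing $x$. The map $F$ is *non-renormalizable* if no iterate has a polynomial-like restriction of degree at least two with connected filled Julia set.

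Call $F$ *natural* if it has a critical point and the following hold.

**(N1)** The components of $U$ are surrounded in $V$ by annuli whose moduli are bounded below.

**(N2)** If $Y$ is a finite union of puzzle pieces containing the critical points of $F$, then the set of points of $K(F)$ whose orbits avoid $Y$ has zero area.

These conditions imply that $F$ is *dynamically natural* in the sense of [CDKS]. The following theorem is due to Kozlovski and van Strien [KS]. We use it in the form given by Clark, Drach, Kozlovski and van Strien [CDKS, Theorem 6.1].

**Theorem 2.3.** *Let $F:U\to V$ and $\tilde F:\tilde U\to\tilde V$ be non-renormalizable box mappings.*

*(a) If $F$ is natural, then $\operatorname{diam}P_n(x)\to0$ for every $x\in K(F)$.*

*(b) Suppose both maps are natural and are conjugate by a homeomorphism $h:\overline V\to\overline{\tilde V}$. Suppose that $h$ agrees on $V\setminus U$ with a quasiconformal homeomorphism $H:V\to\tilde V$. Then there is a quasiconformal conjugacy that agrees with $H$ on $V\setminus U$.*

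*(c) If $U$ has finitely many components, then $F$ has no measurable invariant line field on $K(F)$.*

In [CDKS], part (b) requires only that $H$ respect the boundary dynamics and that the maps be combinatorially equivalent with respect to $H$. Our hypothesis implies this, since $h$ carries the curves defining the itineraries, and all their lifts, to the corresponding curves for $\tilde F$. The exceptional Lattès box mappings of [CDKS] do not occur in (c), where $K(F)$ is compact and nowhere dense.

## 3. A puzzle for every topologically expanding map

Nice couples were constructed under quantitative hypotheses in [R] and [PR]. We avoid such hypotheses by measuring a set near a critical point by the size of a far forward image, in the spirit of the visual metrics of [HP]. We also need Jordan boundaries.

**Proposition 3.1.** *There are arbitrarily small Jordan discs $c\in V^c\Subset\hat V^c$, for $c\in\mathcal C$, such that the unions $V=\bigcup V^c$ and $\hat V=\bigcup\hat V^c$ satisfy*
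$$\overline{\bigcup_{n\ge1}f^n(\partial V\cup\partial\hat V)}\ \cap\ \overline{\hat V}=\emptyset.\tag{3.1}$$

*Proof.* **Step 1: scales.** Choose $r$ with $6r\le r_0$ so small that (E2) applies to discs of radius $6r$. Choose $N\geq1$ with $\eta(N)<r$.

Let $b(c)$ be the number of critical points in $\{f^k(c):k\ge1\}$. No point of $\mathcal C$ is periodic. Hence $b(c)\le m-1$, and $b(c')<b(c)$ whenever $f^k(c)=c'$ with $k\ge1$.

For a large integer $T$ put $T_c=T-Nb(c)$. For $1\le t\le6$ let $B^c(t)$ be the pullback of order $T_c$ of $D(f^{T_c}(c),tr)$ that contains $c$. These sets are simply connected and shrink to $c$ as $T\to\infty$. Take $T$ so large that:

- the sets $B^c(6)$ have disjoint closures;
- if $1\le k<mN$ and $f^k(B^c(6))$ meets $B^{c'}(6)$, then $f^k(c)=c'$.

Suppose a pullback $W$ of order $k\ge1$ of $B^{c'}(6)$ meets $B^c(6)$. Either $k\ge mN$ or $b(c')<b(c)$. In both cases $k+T_{c'}-T_c\ge N$, so $\operatorname{diam}f^{T_c}(W)<r$. Consequently, for $1\le t\le5$,
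$$W\cap B^c(t)\ne\emptyset\quad\Longrightarrow\quad W\subset B^c(t+1).\tag{3.2}$$

**Step 2: clusters of pullbacks are small.** Put
$$B=\bigcup_cB^c(5),\qquad O_j=\bigcup_{k=0}^jf^{-k}(B),\qquad O=\bigcup_jO_j.$$
We claim that each component of $O_j$ lies in a pullback of some $B^c(6)$. This is clear for $j=0$.

If it holds for $j$, then each component of $f^{-1}(O_j)$ lies in such a pullback of positive order. By (3.2), the components that meet $B^c(5)$ lie in $B^c(6)$. The sets $B^c(6)$ are disjoint and $O_{j+1}=B\cup f^{-1}(O_j)$, so the claim holds for $j+1$.

Passing to increasing unions gives:

- every component of $f^{-1}(O)$ that meets $B^c(t)$, $t\le5$, lies in $B^c(t+1)$;
- every component of $f^{-n}(O)$ has diameter at most $\eta(n)$.

**Step 3: Jordan curves.** For $t\in\{1,3\}$, let $G$ be the component containing $c$ of the open set $B^c(t)\cup f^{-1}(O)$. Then $G\subset B^c(t+1)$, so $\overline G\subset B^c(t+2)$. Also $\partial G\cap f^{-1}(O)=\emptyset$.

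We show that $\overline G$ is locally connected. Given $\varepsilon>0$, choose $n\geq 1$ with $\eta(n)<\varepsilon$. Let $Q$ be the union of $B^c(t)$ and those components of $f^{-k}(B)$, $1\le k<n$, that lie in $G$. This is a finite union of pullbacks of round discs. It is therefore a finite union of connected sets $Q_i$ of diameter less than $\varepsilon$.

The rest of $G$ is covered by components of $f^{-n}(O)$, and each of these meets $Q$ because $G$ is connected. Add to each $Q_i$ the components that meet it. This writes $G$ as a finite union of connected sets of diameter at most $3\varepsilon$. By Sierpiński's criterion, $\overline G$ is a locally connected continuum.

The closure of a domain has no cut point. Each complementary component of a locally connected plane continuum without cut points is bounded by a Jordan curve. Apply this to the component of $\hat{\mathbb C}\setminus\overline G$ containing the connected set $\hat{\mathbb C}\setminus B^c(t+2)$. The other side of its boundary is a Jordan disc that contains $G$, has closure in $B^c(t+2)$, and has boundary in $\partial G$.

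Call this disc $V^c$ when $t=1$ and $\hat V^c$ when $t=3$. Then $\overline{V^c}\subset B^c(3)\subset\hat V^c$ and $\overline{\hat V^c}\subset B$. All forward images of the two boundaries avoid the open set $B$, which gives (3.1). ∎

Fix $V$ and $\hat V$ so small that the following hold.

**(V1)** Each $\hat V^c$ lies in $D(c,r_0)$, and (E2) applies to it.

**(V2)** $\overline{\hat V}$ is disjoint from the closure of the critical orbits in the Fatou set.

**(V3)** If $c\in\mathcal C$ and $f^n(c)\in\overline{\hat V}$, then the closure of $\{f^j(c):j\ge n\}$ meets $\mathcal C$.

Condition (V3) is automatic if $\omega(c)$ meets $\mathcal C$. Otherwise the noncritical points of the orbit of $c$ stay away from $\mathcal C$, and we make $\overline{\hat V}$ avoid them. We also choose coordinates with $\infty\notin\overline{\hat V}$.

A *piece* is a pullback of a component of $V$. By (3.1), (V2) and (V3), no critical orbit meets $\partial V$. So pieces are Jordan discs. By (3.1), two distinct pieces either have disjoint closures, or the one of larger order is compactly contained in the other. A piece of order $n$ meets $J$ and has diameter at most $\eta(n)$. Pullbacks of components of $\hat V$ are also nested or disjoint.

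Put
$$K=\{z:f^j(z)\notin V\text{ for all }j\ge0\},\qquad K_n=f^{-n}(K),\qquad K_\infty=\bigcup_nK_n.$$
The compact sets $K_n$ increase, and $\partial V\subset K$. The components of $\hat{\mathbb C}\setminus K_n$ are the maximal pieces among those of order at least $n$. Thus Lemma 2.2 applies to $K_n$, and $K_\infty$ is dense. Each component of $\hat{\mathbb C}\setminus K$ is mapped conformally onto a component of $V$ by the first entry map.

The first return map $F:U\to V$, with $U=V\setminus K_1$, is a box mapping. Its puzzle pieces are the pieces contained in $V$, and $K(F)=V\setminus K_\infty$. Since pieces shrink, $F$ is non-renormalizable.

For a piece $P$, let $\hat P\supset P$ be the pullback of the same order of the corresponding component of $\hat V$.

**Lemma 3.2.** *The set $\hat P$ meets the boundary of no piece of smaller order. If $R$ is a component of $U$ of order $k$, then $\hat R\subset V$ and $f^j(\hat R)\cap V=\emptyset$ for $0<j<k$. Moreover, $\hat R$ is simply connected and $\deg(f^k|\hat R)\le d$.*

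*Proof.* The first statement holds because forward images of $\partial V$ avoid $\hat V$. In particular, for $0\le j<k$ the connected set $f^j(\hat R)$ lies on the same side of $\partial V$ as $f^j(R)$. This gives the second statement.

Critical points outside $V$ never enter $\hat V$, so $f^{k-1}$ is conformal on $f(\hat R)$. Finally, $\hat R$ contains at most one critical point, which gives the last statement. ∎

## 4. Invariant line fields

**Proposition 4.1.** *If a topologically expanding map $f$ has a measurable invariant line field on $J$, then $f$ is a flexible Lattès map.*

*Proof.* Let $\mu$ be the line field. If $U'$ is a finite union of components of $U$, then $\mu$ vanishes almost everywhere on $K(F|U')$, by Theorem 2.3(c). There are countably many such sets. So we can choose a point $x\ne\infty$ of approximate continuity of $\mu$, with $|\mu(x)|=1$, whose orbit meets none of them.

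We claim that there are a small simply connected domain $W$ and times $n_i\to\infty$ such that:

- the points $f^{n_i}(x)$ lie in a compact subset of $W$;
- $f^{n_i}$ has bounded degree on the pullback $Q_i$ of $W$ of order $n_i$ containing $x$.

If the orbit of $x$ enters $K$, take for $W$ a small disc about one of its limit points. The claim follows from (E1), since $K\cap J$ contains no critical point.

Otherwise $x$ visits $V$ infinitely often. The return times are unbounded, since there are finitely many pieces of each order. Take a visit $f^t(x)$ whose return time $k$ exceeds all earlier ones, and let $R$ be the component of $U$ containing it. By Lemma 3.2, no point of $\hat R$ returns to $V$ before time $k$. So $t$ is the first time at which $x$ enters $\hat R$.

The pullbacks of $\hat R$ along $x,f(x),\dots,f^t(x)$ are pairwise disjoint. Otherwise two of them would be nested, and $x$ would enter $\hat R$ earlier. Each critical point thus lies in at most one of them. The pullback of $\hat V$ of order $t+k$ at $x$ therefore has degree at most $d^{2d-1}$, and $f^{t+k}(x)\in V\Subset\hat V$. There are infinitely many such visits, so the claim holds with $W$ a component of $\hat V$.

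We finish with the usual blow-up argument (compare [M, H]). Let $\phi_i:\mathbb D\to Q_i$ be the Riemann maps with $\phi_i(0)=x$ and $\phi_i'(0)>0$. Along a subsequence, $(\phi_i-x)/\phi_i'(0)$ converges to a univalent map $\phi$. We may also assume that $f^{n_i}\circ\phi_i$ converges to a nonconstant map $\psi$. Indeed, after uniformizing $W$, these maps are Blaschke products of bounded degree that send $0$ into a compact set.

Since $\operatorname{diam}Q_i\to0$, Koebe's theorem and approximate continuity show that $\phi_i^*\mu$ converges locally in measure to the pullback by $\phi$ of a constant line field. By invariance, $\phi_i^*\mu=(f^{n_i}\circ\phi_i)^*\mu$, and this converges in measure to $\psi^*\mu$ on a disc where $\psi$ is univalent.

So $\mu$ agrees almost everywhere with a holomorphic line field on a nonempty open subset of $J$. A map with such an invariant line field is a flexible Lattès map [M, Lemma 3.16]. ∎

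## 5. A slice of parameter space

We now fix the critical multiplicities and the dynamics on the Fatou set, leaving at least one parameter for each point of $\mathcal C$.

**Lemma 5.1.** *There is a germ at $f$ of an analytic set $S\subset\mathrm{Rat}_d$, of dimension at least $m$ at every point, with the following properties.*

*(S1) Each critical point $c$ of $f$ continues holomorphically to a critical point $c(g)$ of $g\in S$, of the same local degree. These are all the critical points of $g$.*

*(S2) Let $A$ be open and relatively compact in the Fatou set, with $f(A)\subset A$. For $g\in S$ near $f$ there are univalent maps $\varphi_g:A\to\hat{\mathbb C}$, holomorphic in $g$, such that $\varphi_f=\mathrm{id}$, $g\circ\varphi_g=\varphi_g\circ f$, and $\varphi_g(c)=c(g)$ for critical points $c\in A$. As $g\to f$, they tend uniformly to the identity.*

*(S3) The only map in $S$ that is Möbius conjugate to $f$ is $f$ itself.*

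*Proof.* Let $q$ be the number of distinct critical points in the Fatou set.

Near a critical point $c$ of local degree $e_c$, the critical points of $g$ are the roots of a Weierstrass polynomial of degree $e_c-1$. Let $c(g)$ be their barycentre in a chart; it is holomorphic on a neighbourhood of $f$ in $\mathrm{Rat}_d$. Requiring the roots to coincide imposes $e_c-2$ equations. Since $\sum(e_c-1)=2d-2$ and $\dim\mathrm{Rat}_d=2d+1$, we get a set of dimension at least $m+q+3$ at every point on which (S1) holds.

Next we impose $q$ equations to obtain (S2). In each attracting cycle choose a point $p$, of period $s$ say. Choose a small Koenigs or Böttcher disc $\Delta\ni p$, with coordinate $\kappa_f$, containing no critical point other than possibly $p$. For $z$ in the basin of the cycle, let $k(z)$ be its first entry time into $\Delta$. For each critical point $c$ in this basin we want
$$\kappa_g\big(g^{k(c)}(c(g))\big)=\kappa_f\big(f^{k(c)}(c)\big).\tag{5.1}$$

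- *Nonzero multiplier.* Require the multiplier to stay constant, and let $\kappa_g$ be the Koenigs coordinate. Some critical point in the basin has infinite orbit. For this point (5.1) is achieved by rescaling $\kappa_g$. Impose (5.1) for the others.
- *Zero multiplier.* For each critical point $c$ on the cycle, require that $c(g)$ be mapped to the continuation of the next critical point on the cycle, in the same number of steps as for $f$. Then the cycle persists with the same local degree, the Böttcher coordinate $\kappa_g$ is holomorphic in $g$, and (5.1) holds for these points. Impose (5.1) for the others.

In both cases we have used one equation per critical point. Also, $\kappa_g$ conjugates $g^s$ to a map independent of $g$.

For $z$ in the basin we seek a holomorphic germ $\varphi$ at $(f,z)$ with
$$\varphi_f=\mathrm{id},\qquad\kappa_g\circ g^k\circ\varphi_g=\kappa_f\circ f^k,\qquad k=k(z).$$
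Such a germ is unique: use the implicit function theorem at nearby noncritical points of $f^k$, and then the identity theorem. It also satisfies the equation with $k+s$ in place of $k$.

We construct the germs by induction on $k(z)$. On $\Delta$ take $\kappa_g^{-1}\circ\kappa_f$. At a noncritical point $z$, pull back the germ at $f(z)$ by the local inverse of $g$.

At a critical point $c\notin\Delta$, equation (5.1) says that $g^k(c(g))=\varphi_g(f^k(c))$. For $1\le i<k$, the local conjugacies already constructed show that $\varphi_g(f^i(c))$ is the only $g$-preimage of $\varphi_g(f^{i+1}(c))$ near $f^i(c)$. Descending on $i$ gives $g(c(g))=\varphi_g(f(c))$. The local degrees at $c$ and $c(g)$ agree, so extracting an $e_c$-th root gives the germ at $c$, with $\varphi_g(c)=c(g)$.

By uniqueness the germs patch together over a neighbourhood of $\overline A$ and conjugate $f$ to $g$. For $g$ near $f$ the resulting map is close to the identity there, so it is injective on $A$. This proves (S2).

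Finally, the conjugacy class of $f$ is a locally closed submanifold of dimension three. Three more equations, transverse to it, give (S3). ∎

## 6. Shadowing implies rigidity

In this section $f$ is not a flexible Lattès map.

**Proposition 6.1.** *There are $\varepsilon>0$ and a representative of the germ $S$ with the following property. If $X\subset S$ is connected, contains $f$, and*
$$\operatorname{dist}\big(g^n(c(g)),f^n(c)\big)\le\varepsilon\qquad\text{for all }g\in X,\ c\in\mathcal C,\ n\ge0,\tag{6.1}$$
*then $X=\{f\}$.*

The proof has five steps.

### Step 1. The set $K$ moves holomorphically

By (E1), discs of a fixed small radius pull back univalently along orbits in $K\cap J$. The pullbacks shrink uniformly, so $|Df^n|\to\infty$ uniformly on $K\cap J$. Hence there is a smooth conformal metric on the sphere in which $\|Df\|>1$ on $K\cap J$. We use this metric throughout the section; the change only affects the value of $\varepsilon$.

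By (E3), we can choose $A$ as in (S2) so that it contains the attracting cycles and the Fatou critical points, and so that $\|Df\|>1$ on the compact set $Z=K\setminus A$. If $J=\hat{\mathbb C}$, take $A=\emptyset$. There are $\lambda>1$ and a small $\rho>0$ such that every $g$ near $f$ expands distances by at least $\lambda$ on each disc $D(z,\rho)$, $z\in Z$.

Fix $\varepsilon<\rho$ with $\overline{D(c,2\varepsilon)}\subset V^c$ for all $c\in\mathcal C$. Then fix a positive $\delta<\rho/2$ smaller than each of the following:

- the distance from $K$ to the discs $D(c,2\varepsilon)$;
- the distance from $\partial V$ to $\partial\hat V$;
- the distance from $\hat V$ to $\bigcup_{n\ge1}f^n(\partial V)$ and to the Fatou critical orbits.

Take $S$ connected and so small that, for $g\in S$, the map $\varphi_g$ is $\delta$-close to the identity. We also require that for each $z\in Z$ the local inverse $G_{g,z}$ of $g$ maps $\overline{D(f(z),\delta)}$ into $\overline{D(z,\delta)}$. By the contraction principle, the equations
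$$h_g=\varphi_g\ \text{ on }K\cap A,\qquad h_g(z)=G_{g,z}\big(h_g(f(z))\big)\ \text{ for }z\in Z$$
have a unique solution $h_g:K\to\hat{\mathbb C}$ within $\delta$ of the identity. It is holomorphic in $g$, and it satisfies $h_f=\mathrm{id}$ and $g\circ h_g=h_g\circ f$.

The map $h_g$ is injective. Suppose $h_g(z)=h_g(z')$ with $z\ne z'$. The two $f$-orbits then stay $2\delta$-close, and their distance grows by a factor $\lambda$ whenever one of the points is in $Z$. So they reach two distinct points of $A$, which contradicts the injectivity of $\varphi_g$.

Thus $h$ is a holomorphic motion of $K$ over $S$. The expansion also gives:
$$\text{if }z\in K\cap J\text{ and }\operatorname{dist}(g^n(w),f^n(z))\le\varepsilon\text{ for all }n\geq0,\text{ then }w=h_g(z).\tag{6.2}$$

Put $K_n(g)=g^{-n}(h_g(K))$. These sets increase with $n$. Now let $X$ be as in the proposition.

### Step 2. Each $K_n$ moves over a space containing $X$

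**Claim.** *There are connected, locally closed analytic sets $S=S_0\supset S_1\supset\cdots\supset X$ such that $h$ extends to a holomorphic motion of $K_n$ over $S_n$, with $h_g(K_n)=K_n(g)$ and $g\circ h_g=h_g\circ f$.*

Assume this for $n$. For a critical point $c$, write $v=f(c)$ and $v(g)=g(c(g))$. We impose one condition for each $c$.

*Case $v\in K_n$.* Impose the analytic condition $v(g)=h_g(v)$. For Fatou critical points it holds by (S2).

For $c\in\mathcal C$ and $g\in X$, (6.1) and (6.2) give $g^n(v(g))=h_g(f^n(v))$. So $v(g)=h_g(y)$ for a unique $y$ in the finite set $f^{-n}(f^n(v))$. The possible values of $y$ partition $X$ into finitely many closed sets. Since $X$ is connected and contains $f$, we have $y=v$ throughout $X$.

*Case $v\notin K_n$.* Then $c\in\mathcal C$. By (V3) there is $j\ge n$ with $\operatorname{dist}(f^j(v),\mathcal C)<\varepsilon$. Impose the open condition $\operatorname{dist}(g^j(v(g)),\mathcal C)<2\varepsilon$, which holds on $X$ by (6.1). It implies $g^j(v(g))\notin h_g(K)$, and hence $v(g)\notin K_n(g)$.

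Let $S_{n+1}$ be the component containing $X$ of the subset of $S_n$ defined by these conditions. For $y\in K_n$ consider
$$\Gamma_y=\{(g,w)\in S_{n+1}\times\hat{\mathbb C}:g(w)=h_g(y)\}.$$
The graph of $c(\cdot)$ lies in $\Gamma_y$ if $f(c)=y$, and is disjoint from $\Gamma_y$ otherwise. In the first case it is open in $\Gamma_y$, because the local degree is constant. Away from these graphs the implicit function theorem applies. So $\Gamma_y\to S_{n+1}$ is a finite unbranched covering.

Over the universal cover of $S_{n+1}$, the sheets of these coverings give a holomorphic motion $\tilde h$ of $K_{n+1}$. It extends $h$ and has image $K_{n+1}(g)$. It remains to show that it descends to $S_{n+1}$.

Let $s,s'$ lie over the same $g$. The maps $\tilde h_s$ and $\tilde h_{s'}$ are continuous by (T1), and both are lifts of $h_g\circ f$ under $g$. They agree at critical points, and they send noncritical points to noncritical points. So the set where they agree is open and closed in $K_{n+1}\setminus\operatorname{Crit}(f)$. It contains $\partial V$, and $K_{n+1}\setminus\operatorname{Crit}(f)$ is connected by Lemma 2.2. Hence $\tilde h_s=\tilde h_{s'}$, and the claim is proved.

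Fix $g\in X$, and write $h=h_g$, now defined on $K_\infty$. By (T1), $h|K_n$ extends to a quasiconformal homeomorphism $H_n$ of the sphere. At this stage we have no uniform bound on the dilatations.

If $F$ has no critical point, then all critical values of $f$ lie in $K$. The conditions above are then the same for every $n$, so $S_n=S_1$ for $n\ge1$. Thus the dense set $K_\infty$ moves holomorphically over $S_1$, and $h$ extends to a quasiconformal conjugacy by (T1). In that case we go directly to Step 5. In Steps 3 and 4 we assume that $F$ has a critical point.

### Step 3. The box mapping of $g$

For a piece $P$ of order $k$, put $P_g=H_n(P)$ with $n\ge k$. This depends only on $h|\partial P$, since $H_n$ preserves orientation. Put $V_g=H_0(V)$.

If $k\ge1$, then $P_g$ is a component of $\hat{\mathbb C}\setminus K_k(g)$. So $g$ maps it properly onto a component of $\hat{\mathbb C}\setminus K_{k-1}(g)$. The boundary values show that this component is $f(P)_g$, and that $\deg(g|P_g)=\deg(f|P)$.

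Therefore $P\mapsto P_g$ is a bijection from the pieces to the $g$-pullbacks of the components of $V_g$. It preserves orders, inclusions, disjointness, dynamics and degrees. In particular, the first return map of $g$ to $V_g$ is a box mapping $F_g:U_g\to V_g$, with $U_g=H_1(U)$.

*The map $F_g$ is non-renormalizable.* Suppose a restriction of $F_g^s$ were polynomial-like with connected filled Julia set. That set would lie in a single nest of puzzle pieces. The nest would be invariant under $F_g^s$, with degree at least two on every deep piece. The corresponding nest of $F$ would shrink to a point of $J$ that is fixed and critical for $F^s$. This is impossible.

*The map $F_g$ is natural.* The curve $h|\partial V^c$ is $\delta$-close to the identity. By the choice of $\delta$ and a winding number argument,
$$c(g)\in D(c,2\varepsilon)\subset V_g^c\Subset\hat V^c.$$
Also, $\hat V$ is disjoint from the forward images of $\partial V_g$ and from the orbits of the remaining critical points of $g$. So the proof of Lemma 3.2 applies to $(g,V_g,\hat V)$. Together with (T3), it gives (N1).

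For (N2), let $Y$ be a finite union of puzzle pieces of $F_g$, of depth at most $\ell$, containing its critical points. Let $E$ be the set of points of $K(F_g)$ whose orbits avoid $Y$.

Each component of $V_g$ contains a disc disjoint from $E$. Indeed, for $f$, each $V^c$ contains a pullback of any given piece, because backward orbits are dense in $J$. This property transfers to $g$.

Let $x\in E$, and let $P_n$ be the puzzle pieces of $F_g$ containing $x$. Along the orbit of $x$, puzzle pieces of depth at least $\ell$ contain no critical point of $F_g$. By Lemma 3.2, $\hat P_n\subset P_{n-1}$. The set $\hat P_n$ is a pullback, under $F_g^{n-1}|P_{n-1}$, of the extension $\hat R$ of a component $R$ of $U_g$. So it is simply connected, and it maps onto a component of $\hat V$ with degree at most $d^{\ell+1}$.

By (T3), the disjoint annuli $\hat P_n\setminus\overline{P_n}$ have moduli bounded below, so $\operatorname{diam}P_n\to0$. By (T3) again, $P_n$ contains a disc of comparable diameter that is disjoint from $E$. Thus no point of $E$ is a density point of $E$, and (N2) follows.

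Taking $g=f$ shows that $F$ is natural too.

### Step 4. A quasiconformal conjugacy

Let $z\notin K_\infty$, and let $Q_n$ be the component of $\hat{\mathbb C}\setminus K_n$ containing $z$. The intersection of the sets $(Q_n)_g$ is a nonempty continuum. An iterate of $g$ maps it into the intersection of a nest of puzzle pieces of $F_g$. By Theorem 2.3(a), it is therefore a single point, which we call $h(z)$.

This extends $h$ to a bijection of the sphere with $g\circ h=h\circ f$ and $h(P)=P_g$ for every piece $P$. By construction, $h$ is continuous at points outside $K_\infty$.

Let $z\in K_\infty$. Its orbit meets $\partial V$ at most once. So for large $n$ we have $z\in K_n$, and $z$ lies on the boundary of no component of $\hat{\mathbb C}\setminus K_n$. Components approaching $z$ then have diameters tending to zero. The maps $h$ and $H_n$ agree on $K_n$ and give the same image to each complementary component. Hence $h$ is continuous at $z$.

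So $h$ is a topological conjugacy, and it agrees with $H_1$ on $V\setminus U$. By Theorem 2.3(b), there is a quasiconformal conjugacy $\Psi:V\to V_g$ from $F$ to $F_g$ with $\Psi=h$ on $V\setminus U$.

We show by induction that $\Psi=h$ on $V\setminus F^{-n}(V)$ for all $n\ge1$. Assume this for $n$, and let $P$ be a puzzle piece of depth $n$ and order $k$. The two maps agree on $\partial P$. On $\overline P\setminus F^{-n-1}(V)$ both are lifts of $h\circ f^k$ under $g^k$. By Lemma 2.2, this set stays connected when the critical points of $f^k$ are removed. So the lifts coincide, which completes the induction. By density, $\Psi=h$ on $V$.

Thus $h$ is quasiconformal on $V$. First entry maps are conformal, so $h$ is uniformly quasiconformal on $\hat{\mathbb C}\setminus K$. It agrees with $H_0$ on $K$, so it is quasiconformal on the sphere by (T2).

### Step 5. Conclusion

The set $K\cap A$ contains a neighbourhood of the attracting cycles, and $h=\varphi_g$ there. Since $h$ is a conjugacy, (E3) shows that it is conformal on the Fatou set.

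The Beltrami coefficient of $h$ is therefore $f$-invariant and supported on $J$. It vanishes by Proposition 4.1. So $h$ is a Möbius transformation, and $g=f$ by (S3). This proves Proposition 6.1. ∎

## 7. Proofs of the main results

The next lemma shows that, on a connected set of parameters, control of a critical orbit at one time gives control at all earlier times.

**Lemma 7.1.** *For every $\varepsilon>0$ there are $r>0$ and a neighbourhood $\mathcal U$ of $f$ with the following property. Let $X\subset S\cap\mathcal U$ be connected and contain $f$. Let $c\in\mathcal C$, and put $E_k=\{g^k(c(g)):g\in X\}$. If $E_n\subset\overline{D(f^n(c),r)}$ for some $n$, then $\operatorname{diam}E_k<\varepsilon$ for all $k\le n$.*

*Proof.* By (E1), choose $r\le r_0/2$ so that all pullbacks of the discs $D(x,2r)$, $x\in J$, have diameter less than $\varepsilon$. Choose $N\geq1$ with $\eta(N)<r$. Choose $\mathcal U$ so that $\sup_z\operatorname{dist}(g^i(z),f^i(z))<r$ for all $g\in\mathcal U$ and $i\le N$.

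Each $E_k$ is connected and contains $f^k(c)$. Suppose $E_k\subset\overline{D(f^k(c),r)}$. For $0\le i\le\min(N,k)$ we then have $f^i(E_{k-i})\subset D(f^k(c),2r)$. So $E_{k-i}$ lies in a single pullback of order $i$ of this disc.

It follows that $\operatorname{diam}E_{k-i}<\varepsilon$. If $k\ge N$, it also follows that $E_{k-N}\subset D(f^{k-N}(c),r)$. Apply this successively to $k=n,\ n-N,\ n-2N,\dots$ ∎

We use the following fact. Let $\Omega$ be a nonempty, locally closed analytic subset of an affine space, of dimension at least $m$ at every point. Then every proper holomorphic map from $\Omega$ to an $m$-dimensional polydisc is onto. Indeed, its fibres are compact analytic sets, hence finite. By Remmert's theorem its image is then a closed analytic set of dimension $m$.

**Proof of Theorem C.** Take $\varepsilon$ and $S$ from Proposition 6.1, and then $r$ and $\mathcal U$ from Lemma 7.1. Let $\mathbb B\Subset\mathcal U$ be a coordinate ball about $f$ such that $S\cap\overline{\mathbb B}$ is compact. Define
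$$\Xi_n(g)=\big(g^n(c(g))\big)_{c\in\mathcal C},\qquad\Pi_n=\prod_{c\in\mathcal C}D(f^n(c),r).$$
Let $\Omega_n$ be the component containing $f$ of $\{g\in S\cap\mathbb B:\Xi_n(g)\in\Pi_n\}$.

Any Hausdorff limit of a subsequence of the sets $\overline{\Omega_n}$ is a continuum in $S$ containing $f$. It satisfies (6.1) by Lemma 7.1, so it equals $\{f\}$ by Proposition 6.1. Therefore
$$\operatorname{diam}\Omega_n\longrightarrow0.$$
For large $n$ we thus have $\overline{\Omega_n}\subset\mathbb B$. This makes $\Xi_n:\Omega_n\to\Pi_n$ proper, and hence onto. This is a form of the large scale condition of [AGMV].

Pass to a subsequence along which $f^n(c)\to x_c\in J$ for each $c\in\mathcal C$. Backward orbits are dense in $J$, so there are $y_c\in D(x_c,r/4)$ and $\ell_c\geq0$ with $f^{\ell_c}(y_c)=a_c(f)$. In a chart at $a_c(f)$ put
$$u_c(g,w)=g^{\ell_c}(w)-a_c(g).$$
Choose small closed discs $\Delta_c\subset D(x_c,r/2)$ centred at $y_c$, and $\beta>0$, such that $|u_c(f,\cdot)|\ge3\beta$ on $\partial\Delta_c$. For large $n$ in the subsequence we have $\prod_c\Delta_c\subset\Pi_n$, and
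$$|u_c(g,w)-u_c(f,w)|<\beta\qquad\text{for }g\in\overline{\Omega_n},\ w\in\Delta_c.$$

Let $\Omega_n'$ be the set of $g\in\Omega_n$ such that, for all $c\in\mathcal C$,
$$g^n(c(g))\in\operatorname{int}\Delta_c\qquad\text{and}\qquad\big|u_c\big(g,g^n(c(g))\big)\big|<\beta.$$
This set is open in $S$. It is nonempty because $\Xi_n$ takes the value $(y_c)_c$.

Consider the map $g\mapsto\big(u_c(g,g^n(c(g)))\big)_c$ from $\Omega_n'$ to the polydisc of radius $\beta$. It is proper, because $\Xi_n$ is proper and $|u_c(g,\cdot)|>2\beta$ on $\partial\Delta_c$. So it takes the value $0$.

This gives $g\in\Omega_n$ with $g^{n+\ell_c}(c(g))=a_c(g)$ for every $c\in\mathcal C$. Since $\Omega_n$ shrinks to $f$, the theorem follows. ∎

**Proof of Theorem A.** Suppose first that $f$ is not a flexible Lattès map. Apply Theorem C with $a_c(g)=c(g)$. Then $c(g)$ is periodic for every $c\in\mathcal C$. By (E3), the other critical points of $g$ lie in attracting basins when $g$ is close to $f$. So $g$ is hyperbolic. If $J=\hat{\mathbb C}$, all its critical points are periodic.

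Now let $J=\hat{\mathbb C}$, and take each $a_c(g)$ to be the continuation of a repelling periodic point of period at least five. All critical points of $g$ then land on a repelling cycle. The map $g$ is not a Lattès map, since its postcritical set has more than four points. The class of such a map lies in $\operatorname{supp}\mu_{\rm bif}$ by [G, Theorem 1.4]; see also [BE]. The support is closed, so it contains $[f]$.

Finally, by [BG], a flexible Lattès map is a limit of strictly postcritically finite maps that are not Lattès maps. These maps expand an orbifold metric, so they are topologically expanding. The case already proved applies to them, and the conclusions pass to the limit. ∎

**Proof of Corollary B.** In cases 1 and 2, $\eta(n)$ decays exponentially for some $r_0>0$ [PRS]. In case 3, $f$ is backward contracting and expanding away from the critical points [RS, §2.1]. So $\eta(n)$ decays at least polynomially [RS, Theorem A]. In each case $f$ is topologically expanding by Lemma 2.1, and Theorem A applies.

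For the last assertion, Theorem A gives one inclusion. The other holds because strictly postcritically finite maps are Collet–Eckmann, and every point of $\operatorname{supp}\mu_{\rm bif}$ is a limit of their classes [BE]. ∎

Theorem A does not cover maps with neutral cycles or Herman rings, or infinitely renormalizable maps, and it does not settle Fatou's conjecture. It does restrict any counterexample. If a map lies outside the closure of the hyperbolic maps, then for every $e>0$ some nondegenerate continuum meets its Julia set and has all its iterates of diameter at most $e$.
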